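\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}

\title[Switch chains on dense hypergraphs]{Mixing Times of Switch Chains\\ on Perfect Matchings of Dense Hypergraphs}
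\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J10; Secondary 05C65, 05C70, 05E45, 68W20}

\begin{document}

\begin{abstract}
The simplicial switch chain on the perfect matchings of an $n$-vertex $k$-uniform hypergraph deletes $L$ edges of the current matching and rematches their vertices at random. We prove that for constant $L$ it mixes in $\Theta(n\log n)$ steps under a single local hypothesis: for some constant $s$, a random $s$-set through any given vertex spans a perfect matching with probability exceeding $1-1/k$ by a constant. The proof is a local-to-global argument for entropy. It needs only weak expansion in most deep links, which it combines with a linearity test.

The hypothesis holds above every asymptotic Dirac threshold, whether or not the value of the threshold is known. We obtain an $O(n\log n)$-time sampler and a fully polynomial randomized approximation scheme for perfect matchings of Dirac hypergraphs, and more generally for $F$-factors, where $F$ is any fixed graph or hypergraph. For clique factors in graphs, and for perfect matchings in $3$-uniform hypergraphs, this determines the exact minimum degree density at which approximate counting becomes tractable, assuming $\mathrm{NP}\ne\mathrm{RP}$.
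\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix $k\ge2$, and let $H$ be a $k$-uniform hypergraph on a set $V$ of $n=km$ vertices. A \emph{perfect matching} of $H$ is a partition of $V$ into $m$ edges. The perfect matchings are the facets of a pure simplicial complex, and we study the down-$L$-up-$L$ walk $\bP_L$ on this complex. One step deletes $L$ uniformly chosen edges of the current matching and replaces them with a uniformly chosen perfect matching of the $kL$ exposed vertices. Following Robertson~\cite{Rob}, we call such a walk a \emph{simplicial switch chain}.

Robertson introduced this viewpoint for graphs with prescribed degrees, and used it to prove the $O(n\log n)$ mixing conjecture of Cooper, Dyer, and Greenhill~\cite{CDG}. His main observation is that links of large codimension are strong expanders even though small links may be disconnected. He calls this \emph{deep link expansion}, and he ends with a general problem.

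\begin{question}[Robertson~\cite{Rob}]\label{q:rob}
Which other complexes have deep link expansion, and is there a structural condition that forces it?
\end{question}

Hypergraph perfect matchings are a basic test case. For $k=2$, Jerrum and Sinclair~\cite{JS} gave a fully polynomial randomized approximation scheme (FPRAS) for the number of perfect matchings in graphs of minimum degree at least $n/2$. Kang and Legrand-Duchesne~\cite{KL} recently proved polynomial mixing of switch chains on perfect matchings of graphs under minimum degree conditions. Canonical path proofs such as that of~\cite{JS} depend on the fact that two matchings differ by paths and cycles, which is false for $k\ge3$. For hypergraphs above the minimum degree threshold that forces a perfect matching, the \emph{Dirac threshold}, the best estimate we know determines the number of perfect matchings within a factor $e^{o(n)}$. It is due to Kwan, Safavi, and Wang~\cite{KSW}, extending work of Cuckler and Kahn~\cite{CK} on graphs. For complete hypergraphs with positive weights of bounded ratio, Barvinok and Samorodnitsky~\cite{BS} approximate the weighted count within a polynomial factor, and this can be amplified by self-reducibility~\cite{SJ}. Dirac hypergraphs are not self-reducible, and we are not aware of an earlier polynomial-time sampler or FPRAS for them when $k\ge3$.

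We answer Question~\ref{q:rob} for matching complexes, with the optimal mixing time. To include partite and weighted problems, let $V$ be divided into classes $V_1,\dots,V_\kappa$ with $|V_i|=k_im$, where the $k_i$ are positive integers with sum $k$. A set $U\subseteq V$ is \emph{balanced of order $j$} if $|U\cap V_i|=k_ij$ for all $i$, and a \emph{block} is a balanced set of order one. We assume that each edge of $H$ is a block and has a weight $w(e)\in[\beta,1]$, where $\beta>0$ is fixed. The weight of a matching is the product of the weights of its edges. Let $Z$ be the total weight of the perfect matchings, and let $\pi$ be the probability measure on them proportional to weight. The walk $\bP_L$ now chooses the replacement edges with probability proportional to weight, so it is reversible with respect to $\pi$. The main case is $\kappa=1$ and $w\equiv1$, in which every $k$-set is a block and $\pi$ is uniform.

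\begin{definition}\label{def:robust}
Call $U\subseteq V$ \emph{matchable} if the induced hypergraph $H[U]$ has a perfect matching. Let $s$ be a positive multiple of $k$, and let $\gamma>0$. A balanced set $U$ is \emph{$(s,\gamma)$-robust} if, for every $v\in U$, the proportion of matchable sets among the balanced $s$-element subsets of $U$ containing $v$ is at least $1-1/k+\gamma$.
\end{definition}

Our main theorem is as follows. Here $t_{\mathrm{mix}}$ is the worst-case total variation mixing time at distance $1/4$, and $\lambda_2$ is the second largest eigenvalue.

\begin{theorem}\label{thm:main}
Fix $k,s,\gamma,\beta$. For every sufficiently large constant $L$ there is a constant $C$ such that, if $V$ is $(s,\gamma)$-robust and $m\ge C$, then $H$ has a perfect matching and
\[
\frac{m\log m}{C}\le t_{\mathrm{mix}}(\bP_L)\le Cm\log m,
\qquad
\frac1{Cm}\le1-\lambda_2(\bP_L)\le\frac Cm .
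\]
\end{theorem}

The proof is completed in Section~\ref{sec:mixing}. For the algorithmic consequences, we count a query to $H$ or $w$, an arithmetic operation, or a random choice as one step.

\begin{theorem}\label{thm:algorithms}
Fix $k,s,\gamma,\beta$, and suppose that $V$ is $(s,\gamma)$-robust and $m$ is sufficiently large. For $0<\varepsilon<1/2$, one can sample from $\pi$ within total variation distance $\varepsilon$ in time $O(n\log n\log(1/\varepsilon))$. One can also compute a number which lies within a factor $1\pm\varepsilon$ of $Z$ with probability at least $3/4$, in time $O(\varepsilon^{-2}n^3\log^2(n/\varepsilon))$.
\end{theorem}

The exponents do not depend on $k$, so the algorithms need not read all of $H$. Taking $s=k$ already covers graphs of minimum degree $(1/2+\gamma)n$, bipartite graphs of minimum degree $(1/2+\gamma)m$, and permanents of $k$-dimensional arrays with entries in $[\beta,1]$.

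Larger values of $s$ reach all Dirac thresholds. Let $F$ be an $r$-uniform hypergraph on $k$ vertices, and let $1\le d<r$. An \emph{$F$-factor} of an $r$-uniform hypergraph $G$ is a family of copies of $F$ in $G$ whose vertex sets partition $V(G)$. If $G$ has $n$ vertices, let $\delta_d(G)$ be the least number of edges containing a $d$-set, divided by $\binom{n-d}{r-d}$. Let $\delta(F,d)$ be the infimum of those $\delta$ for which $\delta_d(G)\ge\delta$ forces an $F$-factor whenever $n$ is large and divisible by $k$. Perfect matchings correspond to $F$ being a single edge. Even in that case, determining $\delta(F,d)$ is a long-studied problem, but we do not need its value.

\begin{corollary}\label{cor:dirac}
Fix $F$, $d$, and $\eta>0$. For hypergraphs $G$ with $k\mid n$ and $\delta_d(G)\ge\delta(F,d)+\eta$, the $F$-factors can be sampled and approximately counted within the time bounds of Theorem~\ref{thm:algorithms}. If $F$ is a single edge, then Theorem~\ref{thm:main} applies to the switch chain on the perfect matchings of $G$.
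\end{corollary}

The degree hypothesis cannot be improved in general.

\begin{corollary}\label{cor:sharp}
Assume $\mathrm{NP}\ne\mathrm{RP}$, and fix $\delta\in(0,1)$.
\begin{enumerate}[label=(\roman*)]
\item For $k\ge3$, the number of $K_k$-factors in graphs with $\delta_1(G)\ge\delta$ has an FPRAS if $\delta>1-1/k$, and has none if $\delta<1-1/k$.
\item The number of perfect matchings in $3$-uniform hypergraphs with $\delta_1(G)\ge\delta$ has an FPRAS if $\delta>5/9$, and has none if $\delta<5/9$.
\end{enumerate}
\end{corollary}

The negative halves follow from known hardness results for the decision problems~\cite{KO,Szy}; our contribution is the positive halves. Theorem~\ref{thm:algorithms} and both corollaries are proved in Section~\ref{sec:applications}, which also treats regular hypergraphs constrained to lie in a given host.

We now describe the method. If all but $j$ edges of a perfect matching are fixed, the corresponding link is the matching complex of $H[U]$, where $U$ is the vertex set of the $j$ free edges. Its \emph{link walk} $\bW^U$ moves from an edge $e$ to a random other edge of a random perfect matching of $H[U]$ containing $e$. One cannot hope to control every deep link. A Dirac hypergraph may induce an arbitrary hypergraph on a small linear-sized set, so even links of linear depth may be disconnected. This rules out a direct use of local-to-global theorems that take a maximum over links, such as~\cite{AL}. What holds is expansion of almost all the links below each facet.

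\begin{theorem}[Deep link expansion]\label{thm:links}
Fix $k,s,\gamma,\beta$, and let $V$ be $(s,\gamma)$-robust. Let $M$ be any perfect matching, and let $U$ be the vertex set of $j\ge2$ uniformly chosen edges of $M$. Then $\lambda_2(\bW^U)\le C/j$ with probability at least $1-Ce^{-cj}$, where $c,C>0$ depend only on the fixed parameters.
\end{theorem}

We first prove this with $o(1)$ in place of $C/j$, and we recover the stated rate only at the end of Section~\ref{sec:mixing}. The usual local-to-global product formula would lose an exponential factor on so weak an input. We avoid this by using a second property of the links, a \emph{linearity test}: if the sum of a function on edges changes little under bounded rematchings, then the function is close to a sum of vertex weights. Sums of vertex weights are constant on perfect matchings, so they carry no information.

Reveal the edges of a random matching in random order, and let $a_t$ be the part of the entropy of a function $f$ that is exposed at step $t$. Together, the two properties give a strict contraction. Up to the contribution of rare bad links, it has the form
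\[
(\ell+c)\,a_t\le a_t+a_{t+1}+\dots+a_{t+\ell-1}+C\,\cE_{\bP_L}(f,\log f),
\]
for constants $\ell,c,C>0$. Summing over $t$ gives a modified log-Sobolev inequality of optimal order (Theorem~\ref{thm:mlsi}), with no loss accumulating from one level to the next.

The constant $L$ is large, and we have not tried to optimize it. Our hypothesis does not cover the simplicity constraint of the classical switch chain, so Theorem~\ref{thm:main} does not subsume~\cite{Rob}. It would be interesting to treat Hamilton cycles in hypergraphs in the same way. We also leave open the codegree densities between $1/k$ and $1/2$, where a perfect matching need not exist but existence can be decided in polynomial time~\cite{KKM}.

Several ingredients are borrowed. Definition~\ref{def:robust} is close to the property graphs of Lang~\cite{Lang}, and its constant comes from the splitting argument of Daykin and H\"aggkvist~\cite{DH}. Absorbers are due to R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS}, and spread measures on matchings of Dirac hypergraphs were built in~\cite{KKKOP,PSSS}. Our linearity test is a relative of direct sum testing~\cite{DDGKS}, and we use the pinning argument of~\cite{Mon,RT}. Decomposing entropy along a martingale is a standard technique for random transpositions~\cite{LY,GQ,Goel} and for down-up walks~\cite{CGM,CLV}. Our handling of bad links adapts the good set--bad set argument of~\cite{Rob}. For recent polynomial bounds on switch chains with arbitrary degree sequences, see~\cite{FQW,OAI}.

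Section~\ref{sec:background} fixes notation and shows that random links inherit robustness. Section~\ref{sec:links} proves the linearity test and weak link expansion. Section~\ref{sec:entropy} proves the entropy inequality, Section~\ref{sec:mixing} derives the mixing bounds, and Section~\ref{sec:applications} gives the applications.

\section{Background and notation}\label{sec:background}

Throughout, $k,s,\gamma,\beta$ are fixed, and
\[
\ell=(k+2)s .
\]
Positive constants $c,C$, and the constants implicit in $O(\cdot)$ and $\asymp$, depend only on these parameters and may change from line to line. Dependence on $L$ is shown by a subscript. The word \emph{robust} means $(s,\gamma)$-robust. Since $\gamma$ is arbitrary, each lemma about robust sets may also be used with $\gamma/2$ in place of $\gamma$, with different constants.

For a probability measure $\mu$ on a finite set and $f>0$, write $\Ent_\mu f=\E_\mu(f\log f)-\E_\mu f\log\E_\mu f$. Relative entropy is denoted $D(\cdot\,\Vert\,\cdot)$. For $a,b>0$, let
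\[
\Psi(a,b)=(a-b)(\log a-\log b).
\]
This function is jointly convex and homogeneous of degree one, hence subadditive. It increases when the larger argument increases or the smaller one decreases, and $\Psi(a,b)\ge4(\sqrt a-\sqrt b)^2$. For a kernel $\bP$ reversible with respect to $\mu$, the Dirichlet form $\cE_{\bP}(f,g)=\E_\mu(f\,(\bI-\bP)g)$ satisfies
\[
\cE_{\bP}(f,\log f)=\frac12\sum_{x,y}\mu(x)\bP(x,y)\Psi(f(x),f(y)).
\]
We use the elementary inequalities
\begin{equation}\label{eq:eta}
(\sqrt t-1)^2\le t\log t-t+1\le(t-1)^2\qquad(t>0),
\end{equation}
and, with $\mu_{\min}$ the least mass of $\mu$, the bounds
\begin{equation}\label{eq:entvar}
\Var_\mu\sqrt f\le\Ent_\mu f\le\Bigl(2+\log\frac1{\mu_{\min}}\Bigr)\Var_\mu\sqrt f .
\end{equation}
The first inequality in~\eqref{eq:entvar} follows from~\eqref{eq:eta}. The second follows from the inequality of Rothaus~\cite{Rot}, $\Ent_\mu g^2\le\Ent_\mu(g-\E_\mu g)^2+2\Var_\mu g$, and the trivial bound $\Ent_\mu h^2\le\log(1/\mu_{\min})\E_\mu h^2$.

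We also use Azuma's inequality in the following form. If $Y$ is a function of a uniformly random $a$-subset of a finite set, and exchanging one element changes $Y$ by at most $b$, then
\begin{equation}\label{eq:azuma}
\Prob(Y\le\E Y-t)\le\exp\bigl(-t^2/(2ab^2)\bigr).
\end{equation}

Let $U$ be a balanced set of order $j$. Write $\cM(U)$ for the set of perfect matchings of $H[U]$, and $Z(U)$ for their total weight. If $U$ is matchable, let $\pi^U$ be the measure on $\cM(U)$ proportional to weight. An \emph{$r$-matching} is an ordered tuple $x=(x_1,\dots,x_r)$ of disjoint edges, and $V(x)$ is its vertex set. Let $X_1,\dots,X_j$ be the edges of $M\sim\pi^U$ in uniformly random order, and let $\pi_r^U$ be the law of $(X_1,\dots,X_r)$. Then
\begin{equation}\label{eq:marginal}
\pi^U_r(x)=\frac{w(x)\,Z(U\setminus V(x))}{j(j-1)\cdots(j-r+1)\,Z(U)} ,
\end{equation}
and, given $(X_1,\dots,X_r)=x$, the remaining edges have law $\pi^{U\setminus V(x)}$. The link walk is $\bW^U(e,e')=\pi_2^U(e,e')/\pi_1^U(e)$.

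An \emph{$r$-trade} in $U$ is an ordered pair $(x,y)$ of $r$-matchings of $H[U]$ with $V(x)=V(y)$. For $r\le\ell$, each $r$-matching belongs to $O(1)$ trades. By~\eqref{eq:marginal}, every $r$-trade satisfies
\begin{equation}\label{eq:balance}
\pi_r^U(x)/w(x)=\pi_r^U(y)/w(y).
\end{equation}

Deleting a balanced set of order $t$ from $U$ changes the proportions in Definition~\ref{def:robust} by $O(t/j)$. Hence, if $U$ is robust and $t=o(j)$, what remains is $(s,\gamma/2)$-robust for large $j$. Robustness also passes to random links.

\begin{lemma}\label{lem:inherit}
Let $V$ be robust, let $M\in\cM(V)$, and let $U$ be the vertex set of $j$ uniformly chosen edges of $M$. Then $U$ is $(s,\gamma/2)$-robust with probability at least $1-Ce^{-cj}$.
\end{lemma}

\begin{proof}
We may assume $j$ is large. Choose the edges in order, condition on the first one, and fix a vertex $v$ in it. Let $Y$ be the proportion of matchable sets among the balanced $s$-subsets of $U$ containing $v$. With probability $1-O(1/j)$, a random such subset has its vertices in $s$ different edges of $M$. Averaged over $U$, its law is therefore within $O(1/j)$ in total variation of a uniform balanced $s$-subset of $V$ containing $v$. Thus $\E Y\ge1-1/k+\gamma-O(1/j)$. Exchanging one chosen edge changes $Y$ by $O(1/j)$. Apply~\eqref{eq:azuma} and take a union bound over the $kj$ vertices of $U$.
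\end{proof}

\section{Deep link expansion}\label{sec:links}

The goal of this section is to show that, in a large robust link, a bounded number of random edges are almost independent. In particular, the nontrivial eigenvalues of the link walk tend to zero.

\begin{theorem}\label{thm:indep}
For each $\varepsilon>0$ there is $j_0$ with the following property. If $U$ is robust of order $j\ge j_0$ and $p=\pi_1^U$, then
\[
\E_{p^{\otimes\ell}}\Bigl(\frac{\pi_\ell^U}{p^{\otimes\ell}}-1\Bigr)^2\le\varepsilon .
\]
\end{theorem}

The proof has three steps. We construct absorbers, use them to find the marginals up to constant factors, and then prove the linearity test. In the next three lemmas, $U$ is robust and its order $j$ is sufficiently large.

Fix a map $\cl:\mathbb Z/k\mathbb Z\to\{1,\dots,\kappa\}$ that takes each value $i$ exactly $k_i$ times. A \emph{listing} of a block assigns its vertices bijectively to the positions $i\in\mathbb Z/k\mathbb Z$, with a vertex of class $\cl(i)$ in position $i$. A tuple $P$ of disjoint blocks \emph{absorbs} a block $A$ if $V(P)\cap A=\varnothing$ and $A\cup V(P)$ has a perfect matching in which no two vertices of $A$ share an edge. Neither $A$ nor the blocks of $P$ need be edges.

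\begin{lemma}\label{lem:absorb}
Let $A\subseteq U$ be a block.
\begin{enumerate}[label=(\roman*)]
\item Let $N$ be a family of at least $j-\ell$ disjoint blocks in $U\setminus A$. Then at least a proportion $\gamma$ of the ordered $(s-1)$-tuples of distinct members of $N$ absorb $A$.
\item The set $U$ is matchable.
\item Let $M\in\cM(U)$, let $r$ be the number of edges of $M$ meeting $A$, and let $R$ be their union. Then $(R\cup V(P))\setminus A$ is matchable for at least $cj^{(r-1)(s-1)}$ ordered tuples $P$ of $(r-1)(s-1)$ other edges of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $B_0=A$ and fix a listing of it. Choose distinct $B_1,\dots,B_{s-1}\in N$ uniformly, with independent uniform listings. For $i\in\mathbb Z/k\mathbb Z$, let $T_i$ consist of the vertex in position $i+b$ of $B_b$, for each $0\le b<s$. The $k$ sets $T_i$ partition $B_0\cup\dots\cup B_{s-1}$, and each contains one vertex of $A$. They are balanced because $k\mid s$.

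The family $N$ covers all but $O(1)$ vertices of $U$. So the law of $T_i$ is within $O(1/j)$ of that of a uniform balanced $s$-subset of $U$ through the $i$th vertex of $A$. Each $T_i$ therefore fails to be matchable with probability at most $1/k-\gamma+O(1/j)$. All of them are matchable with probability at least $k\gamma-O(1/j)\ge\gamma$, and in that case $(B_1,\dots,B_{s-1})$ absorbs $A$.

(ii) Take a partition of $U$ into blocks with as few non-edges as possible. If it contained a non-edge, absorbing that block by (i) would reduce the number of non-edges.

(iii) Split $R\setminus A$ into $r-1$ blocks. Absorb them one after another using (i), each time taking $N$ to be the edges of $M$ that avoid $R$ and have not yet been used. At most $r+(r-1)(s-1)\le ks\le\ell$ edges are ever excluded.
\end{proof}

\begin{lemma}\label{lem:marginals}
For every block $A\subseteq U$ we have $Z(U\setminus A)\asymp j^{1-k}Z(U)$. Consequently:
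\begin{enumerate}[label=(\roman*)]
\item $\pi_r^U(x)\asymp j^{-kr}$ for every $r\le\ell$ and every $r$-matching $x$ of $H[U]$, and in particular $H[U]$ has $\asymp j^k$ edges;
\item every block $A\subseteq U$ is absorbed by at least $cj^{k(s-1)}$ of the $(s-1)$-matchings of $H[U]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We count switchings. Each involves $O(1)$ edges, and so changes weights by a bounded factor.

By Lemma~\ref{lem:absorb}(i), each $M'\in\cM(U\setminus A)$ contains at least $cj^{s-1}$ tuples that absorb $A$. Each tuple gives a matching $M\in\cM(U)$ with $s$ new edges, exactly $k$ of which meet $A$. Given $M$, those $k$ edges are determined, and there are at most $j^{s-k}$ choices for the other new edges. After that, there are $O(1)$ choices for $M'$ and the tuple. Hence $j^{s-1}Z(U\setminus A)\le Cj^{s-k}Z(U)$, which is the upper bound.

For $1\le r\le k$, let $Z_r$ be the total weight of those $M\in\cM(U)$ in which exactly $r$ edges meet $A$. Lemma~\ref{lem:absorb}(iii) converts each such $M$, in at least $cj^{(r-1)(s-1)}$ ways, into a matching $M'\in\cM(U\setminus A)$ with $(r-1)s$ new edges. Each $M'$ arises in $O(j^{(r-1)s})$ ways. Hence $Z_r\le Cj^{r-1}Z(U\setminus A)$, and summing over $r$ gives the lower bound.

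For (i), apply these bounds $r$ times in~\eqref{eq:marginal}, noting that deleting $O(1)$ blocks leaves an $(s,\gamma/2)$-robust set. For (ii), Lemma~\ref{lem:absorb}(i) shows that a sample from $\pi^U_{s-1}$ absorbs $A$ with probability at least $c$. Now use the upper bound in (i).
\end{proof}

For a function $g$ on the edges of $H[U]$ and a matching $x$, put $g(x)=\sum_ig(x_i)$. Define
\[
\|g\|^2=j^{-k}\sum_{e\in H[U]}g(e)^2,
\qquad
\cT(g)=j^{-k\ell}\sum_{\ell\text{-trades }(x,y)}\bigl(g(x)-g(y)\bigr)^2 .
\]
By Lemma~\ref{lem:marginals}, $\|g\|^2\asymp\E_{\pi_1^U}g^2$. For $r\le\ell$, each $r$-trade extends to at least $cj^{k(\ell-r)}$ $\ell$-trades, by appending the same edges to both sides. Thus
\begin{equation}\label{eq:smalltrades}
j^{-kr}\sum_{r\text{-trades }(x,y)}\bigl(g(x)-g(y)\bigr)^2\le C\,\cT(g).
\end{equation}
A \emph{potential} is a function of the form $\psi(e)=\sum_{v\in e}a(v)$, where $a:U\to\R$. Potentials satisfy $\cT(\psi)=0$. The next lemma is an approximate converse.

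\begin{lemma}[Linearity test]\label{lem:test}
For every function $g$ on the edges of $H[U]$ there is a potential $\psi$, with vertex weights satisfying $\|a\|_\infty\le C\|g\|_\infty$, such that
\[
\|g-\psi\|^2\le C\,\cT(g)+\frac Cj\|g\|^2 .
\]
\end{lemma}

\begin{proof}
We use absorbers to extend $g$ to all blocks, and then apply the Hoeffding decomposition.

For a block $A\subseteq U$, let $P_A$ be a uniformly random $(s-1)$-matching that absorbs $A$. Let $Q_A$ be a perfect matching of $A\cup V(P_A)$, chosen by a fixed rule. Put
\[
Y(A)=g(Q_A)-g(P_A),\qquad G(A)=\E\,Y(A).
\]
By Lemma~\ref{lem:marginals}(ii), each value of $P_A$ has probability $O(j^{-k(s-1)})$. If $A=e$ is an edge, then $((e,P_e),Q_e)$ is an $s$-trade, and $Y(e)-g(e)$ is the change of $g$ across it. Jensen's inequality and~\eqref{eq:smalltrades} give
\begin{equation}\label{eq:Gclose}
\|G-g\|^2\le C\,\cT(g).
\end{equation}

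Let $\Omega=\prod_i(U\cap V_{\cl(i)})$, with the uniform measure. Regard $Y$ and $G$ as functions on $\Omega$, setting them to zero on tuples with a repeated entry. If $A$ is uniform in $\Omega$, then $A\cup V(P_A)$ equals any given $ks$-set with probability $O(j^{-ks})$. So any given edge occurs in $P_A$ or $Q_A$ with probability $O(j^{-k})$, and
\begin{equation}\label{eq:Ysecond}
\E\,Y(A)^2\le C\|g\|^2 .
\end{equation}

Write $G=\sum_IG_I$ for the Hoeffding decomposition on $\Omega$. Here $I$ ranges over sets of positions, $G_I$ depends only on the positions in $I$, and $G_I$ has mean zero in each of them. Let $\psi=G_\varnothing+\sum_iG_{\{i\}}$. Since $G$ is invariant under permuting positions of the same class, $\psi$ is a potential. Its vertex weights are $O(\|G\|_\infty)=O(\|g\|_\infty)$.

Fix a position $i$. Let $A,B$ be independent and uniform in $\Omega$, and let $A',B'$ be obtained by exchanging their entries in position $i$. Put
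\[
D_i=G(A)+G(B)-G(A')-G(B').
\]
The components with $i\notin I$ or $I=\{i\}$ cancel in $D_i$. The remaining terms are pairwise orthogonal, because they have mean zero in each of their variables and involve different sets of independent variables. Therefore $\E D_i^2=4\sum_{I\ni i,\,|I|\ge2}\E G_I^2$, and so
\begin{equation}\label{eq:hoeffding}
\E(G-\psi)^2\le\sum_i\E D_i^2 .
\end{equation}

It remains to bound $\E D_i^2$. Choose the four absorbers independently given $A,B$, and put $\widehat D=Y(A)+Y(B)-Y(A')-Y(B')$. Then $\E D_i^2\le\E\widehat D^2$. Let $\mathcal G$ be the event that the $2k$ entries of $A,B$ are distinct, and that the four absorbers avoid these entries and each other. On $\mathcal G$ we have $\widehat D=g(y)-g(x)$, where
\[
x=(P_A,P_B,Q_{A'},Q_{B'}),\qquad y=(Q_A,Q_B,P_{A'},P_{B'}).
\]
Since $A\cup B=A'\cup B'$, this is a $(4s-2)$-trade, and $4s-2\le\ell$. Each such trade arises from $O(1)$ outcomes, and each outcome has probability $O(j^{-2k-4k(s-1)})=O(j^{-k(4s-2)})$. By~\eqref{eq:smalltrades}, $\E(\widehat D^2\one_{\mathcal G})\le C\,\cT(g)$.

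Given any $A$ with distinct entries and any $P_A$, the event $\mathcal G$ fails with probability $O(1/j)$. This is because the entries of $B$ are uniform and the other absorbers have bounded densities. The same holds with $B$, $A'$, or $B'$ in the role of $A$. So~\eqref{eq:Ysecond} gives $\E(\widehat D^2\one_{\mathcal G^c})\le C\|g\|^2/j$. Combining these bounds with~\eqref{eq:Gclose} and~\eqref{eq:hoeffding} proves the lemma.
\end{proof}

We can now prove approximate independence. Pinning some edges makes the next few nearly independent, and the linearity test shows that the resulting marginal hardly depends on which edges were pinned.

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
All $o(1)$ terms are uniform in $U$ as $j\to\infty$. Let $h_t$ be the conditional Shannon entropy of $X_{t+1}$ given $X_1,\dots,X_t$. By exchangeability, $h_t$ is nonincreasing. For $t\le2\sqrt j$, the set remaining after $t$ edges is $(s,\gamma/2)$-robust, so Lemma~\ref{lem:marginals} gives $h_t=k\log j+O(1)$. Hence some $t\le\sqrt j$ satisfies $h_t-h_{t+\ell}=O(j^{-1/2})$. Fix this $t$.

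Let $\sigma=(X_1,\dots,X_t)$. Let $q_\sigma$ and $\xi_\sigma$ be the conditional laws, given $\sigma$, of $X_{t+1}$ and of $(X_{t+1},\dots,X_{t+\ell})$. The chain rule gives
\[
\E\,D(\xi_\sigma\,\Vert\,q_\sigma^{\otimes\ell})=\sum_{i=0}^{\ell-1}(h_t-h_{t+i})=o(1).
\]
By Pinsker's inequality,
\begin{equation}\label{eq:pinned}
\E\,\|\xi_\sigma-q_\sigma^{\otimes\ell}\|_1=o(1).
\end{equation}

Define $g_\sigma(e)=\log(j^kq_\sigma(e)/w(e))$ for edges avoiding $V(\sigma)$, and $g_\sigma(e)=0$ for other edges. By Lemma~\ref{lem:marginals}, $g_\sigma=O(1)$. If an $\ell$-trade $(x,y)$ avoids $V(\sigma)$, then $\xi_\sigma(x)/w(x)=\xi_\sigma(y)/w(y)$ by~\eqref{eq:balance}. Since the logarithm is Lipschitz on $[c,C]$, it follows that
\[
|g_\sigma(x)-g_\sigma(y)|\le Cj^{k\ell}\bigl(|\xi_\sigma(x)-q_\sigma^{\otimes\ell}(x)|+|\xi_\sigma(y)-q_\sigma^{\otimes\ell}(y)|\bigr).
\]
The left side is bounded, so its square obeys the same estimate. Trades meeting $V(\sigma)$ contribute $O(t/j)$ to $\cT(g_\sigma)$. Thus~\eqref{eq:pinned} gives $\E\,\cT(g_\sigma)=o(1)$. Lemma~\ref{lem:test} now supplies potentials $\psi_\sigma$, with bounded vertex weights, such that $\E\,\|g_\sigma-\psi_\sigma\|=o(1)$.

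Let $\tau$ be an independent copy of $\sigma$. The sum $\sum_{e\ni v}q_\sigma(e)$ equals $1/(j-t)$ for $v\notin V(\sigma)$, and is zero otherwise. Hence $\sum_e(q_\sigma-q_\tau)(e)\psi(e)=O(t/j)$ for every potential $\psi$ with bounded vertex weights. Subtract $\psi_\sigma-\psi_\tau$ from $g_\sigma-g_\tau$, and use Cauchy--Schwarz and $q_\sigma,q_\tau=O(j^{-k})$. This gives
\[
\E\sum_e\bigl(q_\sigma(e)-q_\tau(e)\bigr)\bigl(g_\sigma(e)-g_\tau(e)\bigr)=o(1).
\]
Edges meeting $V(\sigma)\cup V(\tau)$ contribute $O(t/j)$. For every other edge, the summand is $\Psi(q_\sigma(e),q_\tau(e))\ge cj^k(q_\sigma(e)-q_\tau(e))^2$. Hence $\E\,\|q_\sigma-q_\tau\|_1=o(1)$.

By exchangeability, $p=\E\,q_\tau$ and $\pi_\ell^U=\E\,\xi_\sigma$. So $\E\,\|q_\sigma-p\|_1=o(1)$, and then~\eqref{eq:pinned} gives $\|\pi_\ell^U-p^{\otimes\ell}\|_1=o(1)$. The ratio $\pi_\ell^U/p^{\otimes\ell}$ is bounded by Lemma~\ref{lem:marginals}, and the theorem follows.
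\end{proof}

\section{Entropy decay of simplicial switch chains}\label{sec:entropy}

In this section we pass from the links to the whole complex, and prove a modified log-Sobolev inequality.

\begin{theorem}\label{thm:mlsi}
For every sufficiently large constant $L$ there is $C_L$ such that, if $V$ is robust and $m\ge L$, then every $f:\cM(V)\to(0,\infty)$ satisfies
\[
\Ent_\pi f\le C_L\,m\,\cE_{\bP_L}(f,\log f).
\]
\end{theorem}

The theorem follows from a contraction estimate in a single link. For a matchable set $U$ of order $j\ge\ell$ and $f:\cM(U)\to(0,\infty)$, write
\[
f_r(x)=\E_{\pi^U}\bigl(f(M)\mid(X_1,\dots,X_r)=x\bigr).
\]
When $U$ is robust and large, $f_\ell$ is defined on all $\ell$-matchings of $H[U]$, and we put
\[
\cJ_U(f)=j^{-k\ell}\sum_{\ell\text{-trades }(x,y)}\Psi\bigl(f_\ell(x),f_\ell(y)\bigr).
\]

\begin{lemma}[Contraction]\label{lem:contract}
There are constants $c_0,C>0$ such that, for every robust $U$ of sufficiently large order and every $f:\cM(U)\to(0,\infty)$,
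\[
(\ell+c_0)\Ent_{\pi_1^U}f_1\le\Ent_{\pi_\ell^U}f_\ell+C\,\cJ_U(f).
\]
\end{lemma}

For independent edges, this would hold with $c_0=0$ and no energy term. The gain $c_0>0$ is what matters. We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:mlsi}, given Lemma~\ref{lem:contract}]
Let $X_1,\dots,X_m$ be the edges of $M\sim\pi$ in random order, and put
\[
f^{(t)}=\E(f(M)\mid X_1,\dots,X_t),\qquad
a_t=\E\bigl(f^{(t+1)}\log f^{(t+1)}\bigr)-\E\bigl(f^{(t)}\log f^{(t)}\bigr).
\]
Then $a_t\ge0$ and $\sum_{t=0}^{m-1}a_t=\Ent_\pi f$. Write $\cE=\cE_{\bP_L}(f,\log f)$.

Fix $t\le m-L$, put $j=m-t$, and let $U$ be the set left uncovered by $X_1,\dots,X_t$. Given these edges, regard $f$ as a function on $\cM(U)$. Then
\[
a_t=\E\,\Ent_{\pi_1^U}f_1,\qquad
a_t+\dots+a_{t+\ell-1}=\E\,\Ent_{\pi_\ell^U}f_\ell .
\]
Call $U$ \emph{good} if it is $(s,\gamma/2)$-robust, and \emph{bad} otherwise. For large $L$, Lemma~\ref{lem:contract} applies to every good $U$. For bad $U$ we use $\Ent_{\pi_1^U}f_1\le\Ent_{\pi^U}f$. This gives
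\begin{equation}\label{eq:level}
(\ell+c_0)a_t\le\sum_{i=0}^{\ell-1}a_{t+i}
+C\,\E\bigl(\one_{\mathrm{good}}\,\cJ_U(f)\bigr)
+C\,\E\bigl(\one_{\mathrm{bad}}\Ent_{\pi^U}f\bigr).
\end{equation}

Consider a good $U$. For an $\ell$-trade $(x,y)$ in $U$, the rest of the matching has the same conditional law given $x$ as given $y$. We may therefore apply Jensen's inequality to $\Psi$. Using also $j^{-k\ell}\le C\pi_\ell^U(x)$, we obtain
\[
\E\bigl(\one_{\mathrm{good}}\,\cJ_U(f)\bigr)
\le C\,\E\sum_{y:\,V(y)=V(x)}\Psi\bigl(f(M),f((M\setminus x)\cup y)\bigr),
\]
where $x$ is a uniformly random $\ell$-tuple of distinct edges of $M\sim\pi$. Extend $x$ to a uniformly random set of $L$ edges of $M$. When $\bP_L$ deletes this set, it chooses each possible replacement with probability at least some $c_L>0$. Since $\Psi\ge0$, the last expression is at most $C_L\cE$.

For bad links, note that $\pi^U$ has least mass at least $\beta^j/(kj)!$. Put $b=\E_\pi\sqrt f$. By~\eqref{eq:entvar},
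\[
\Ent_{\pi^U}f\le Cj^2\Var_{\pi^U}\sqrt f\le Cj^2\,\E_{\pi^U}(\sqrt f-b)^2 .
\]
Given $M$, the set $U$ is the vertex set of $j$ uniformly chosen edges of $M$. Lemma~\ref{lem:inherit} holds for every $M$, so
\begin{align*}
\E\bigl(\one_{\mathrm{bad}}\Ent_{\pi^U}f\bigr)
&\le Cj^2\,\E\Bigl(\bigl(\sqrt{f(M)}-b\bigr)^2\,\Prob(U\text{ is bad}\mid M)\Bigr)\\
&\le Cj^2e^{-cj}\Var_\pi\sqrt f\le Cj^2e^{-cj}\Ent_\pi f .
\end{align*}

The last levels are controlled directly. Let $U$ be the vertex set of the last $L$ edges. By Jensen's inequality,
\[
\sum_{t\ge m-L}a_t=\E\,\Ent_{\pi^U}f\le\E\,\operatorname{Cov}_{\pi^U}(f,\log f)=\cE .
\]
Now sum~\eqref{eq:level} over $0\le t\le m-L$. Each $a_t$ occurs at most $\ell$ times on the right, so
\[
(\ell+c_0)\bigl(\Ent_\pi f-\cE\bigr)
\le\Bigl(\ell+C\sum_{j\ge L}j^2e^{-cj}\Bigr)\Ent_\pi f+C_L\,m\,\cE .
\]
The constants $c_0,c,C$ do not depend on $L$. For large $L$ the coefficient in parentheses on the right is at most $\ell+c_0/2$, and rearranging proves the theorem.
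\end{proof}

It remains to prove Lemma~\ref{lem:contract}. Its terms are homogeneous in $f$, so we assume $\E_{\pi^U}f=1$. For the rest of the section write
\[
p=\pi_1^U,\qquad\varphi=f_1,\qquad\cJ=\cJ_U(f).
\]
Let $\nu=f\pi^U$, and let $\nu_r$ be the law of the first $r$ edges of a randomly ordered sample from $\nu$. By Lemma~\ref{lem:marginals},
\begin{equation}\label{eq:nu}
\nu_1(e)\asymp j^{-k}\varphi(e),\qquad\nu_\ell(x)\asymp j^{-k\ell}f_\ell(x).
\end{equation}
We first show that very large and very small values of $\varphi$ are paid for by $\cJ$. The reason is that absorbers are plentiful in every perfect matching, and hence under every law $\nu$.

\begin{lemma}\label{lem:tails}
There is a constant $K\ge3$ such that
\[
\E_p\Bigl((1+\varphi\log_+\varphi)\,\one_{\{\varphi\notin[1/K,K]\}}\Bigr)\le C\cJ ,
\]
where $\log_+t=\max\{\log t,0\}$.
\end{lemma}

\begin{proof}
For each edge $e$, suppose we choose a nonempty family $\mathcal A_e$ of $\ell$-trades $(x,y)$ with $x_1=e$. Put
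\[
\alpha_e=j^{-k\ell}\sum_{(x,y)\in\mathcal A_e}f_\ell(x),\qquad
\alpha'_e=j^{-k\ell}\sum_{(x,y)\in\mathcal A_e}f_\ell(y).
\]
The families are disjoint, so subadditivity of $\Psi$ gives
\begin{equation}\label{eq:flux}
\sum_e\Psi(\alpha_e,\alpha'_e)\le\cJ .
\end{equation}
We use two choices of families.

For the upper tail, take every $\ell$-matching $x$ such that $x_1=e$ and $(x_2,\dots,x_s)$ absorbs $e$. Pair it with one $y$ in which the vertices of $e$ lie in $k$ different edges. Apply Lemma~\ref{lem:absorb}(i) to each perfect matching containing $e$. With~\eqref{eq:nu}, this gives $\alpha_e\ge c\nu_1(e)\ge cj^{-k}\varphi(e)$. On the other hand, in any perfect matching, $k$ specified edges all appear among the first $\ell$ with probability $O(j^{-k})$. Each $y$ is used $O(1)$ times, so $\alpha'_e\le Cj^{-k}$. If $K$ is large and $\varphi(e)>K$, it follows that
\[
\Psi(\alpha_e,\alpha'_e)\ge j^{-k}\Psi(c\varphi(e),C)\ge c'p(e)\bigl(1+\varphi(e)\log\varphi(e)\bigr)
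\]
for a constant $c'>0$. Sum this using~\eqref{eq:flux}.

For the lower tail, take every $\ell$-matching $y$ such that $e\subseteq V(y)$ and $V(y)\setminus e$ is matchable. Pair it with one $x$ having $x_1=e$. Then $\alpha_e\le C\nu_1(e)\le Cj^{-k}\varphi(e)$. Now fix any perfect matching, and suppose $r\le k$ of its edges meet $e$. In a random order, these come first with probability at least $j^{-k}$. Given this, with probability at least $c$ they are followed by a tuple as in Lemma~\ref{lem:absorb}(iii). The first $\ell$ edges then form one of the chosen matchings $y$. Hence $\alpha'_e\ge cj^{-k}$. If $K$ is large and $\varphi(e)<1/K$, then $\Psi(\alpha_e,\alpha'_e)\ge c'p(e)$. Sum using~\eqref{eq:flux} again.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Let $\widetilde\varphi$ be $\varphi$ truncated to the interval $[1/K,K]$, and put
\[
u=\widetilde\varphi-1,\qquad g=\log\widetilde\varphi,\qquad
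\Phi(x)=\prod_{i=1}^\ell\widetilde\varphi(x_i),\qquad
B=\E_{\pi_\ell^U}\bigl(\sqrt{f_\ell}-\sqrt\Phi\bigr)^2 .
\]
The functions $u$ and $g$ are bounded, have the same sign, and satisfy $|g|\asymp|u|$. Since $\E_p\varphi=1$, Lemma~\ref{lem:tails} and~\eqref{eq:eta} give
\begin{equation}\label{eq:trunc}
\E_p|\varphi-\widetilde\varphi|\le C\cJ,\qquad
\E_p(\varphi g)\ge\Ent_p\varphi-C\cJ,\qquad
\Ent_p\varphi\le C\|u\|^2+C\cJ .
\end{equation}

We first use approximate independence. By~\eqref{eq:eta},
\[
f_\ell\log(f_\ell/\Phi)-f_\ell+\Phi\ge\bigl(\sqrt{f_\ell}-\sqrt\Phi\bigr)^2 .
\]
Taking expectations yields
\[
\Ent_{\pi_\ell^U}f_\ell\ge\ell\,\E_p(\varphi g)+1-\E_{\pi_\ell^U}\Phi+B .
\]
Expand $\Phi=\prod_i(1+u(x_i))$, and let $\bar u=\E_pu$. Then $\bar u$ is bounded, and $|\bar u|\le C\cJ$ by~\eqref{eq:trunc}. Each linear term has mean $\bar u$. Let $\varepsilon>0$ be a constant to be chosen. For large $j$, Theorem~\ref{thm:indep} and Cauchy--Schwarz show that each term of degree $r\ge2$ has mean
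\[
\bar u^{\,r}+O\bigl(\sqrt\varepsilon\,\|u\|^r\bigr)=O\bigl(\cJ+\sqrt\varepsilon\,\|u\|^2\bigr).
\]
Together with~\eqref{eq:trunc}, this gives
\begin{equation}\label{eq:step1}
\Ent_{\pi_\ell^U}f_\ell\ge\ell\Ent_p\varphi+B-C\cJ-C\sqrt\varepsilon\,\|u\|^2 ,
\end{equation}
where $C$ does not depend on $\varepsilon$.

Next we use the linearity test to bound $\|u\|^2$ in terms of $B$. We have $g(x)=\log\Phi(x)$ and $\Phi\asymp1$. So every $\ell$-trade satisfies
\begin{align*}
|g(x)-g(y)|\le C\Bigl(&\bigl|\sqrt{\Phi(x)}-\sqrt{f_\ell(x)}\bigr|
+\bigl|\sqrt{f_\ell(x)}-\sqrt{f_\ell(y)}\bigr|\\
&+\bigl|\sqrt{f_\ell(y)}-\sqrt{\Phi(y)}\bigr|\Bigr).
\end{align*}
Squaring and summing, and using $\pi_\ell^U\asymp j^{-k\ell}$, we get $\cT(g)\le C(B+\cJ)$. By Lemma~\ref{lem:test} there is a bounded potential $\psi$ with
\begin{equation}\label{eq:gpsi}
\|g-\psi\|^2\le C(B+\cJ)+\frac Cj\|u\|^2 .
\end{equation}
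The sum of $\psi$ over the edges of a perfect matching does not depend on the matching. Thus $\psi$ has the same mean under $\nu_1=\varphi p$ as under $p$, and so
\[
\E_p\bigl((\varphi-1)g\bigr)=\E_p\bigl((\varphi-1)(g-\psi)\bigr).
\]
Since $g$ and $\psi$ are bounded, replacing $\varphi-1$ by $u$ changes each side by $O(\cJ)$. As $ug\ge cu^2$, we obtain $\|u\|^2\le C\|u\|\,\|g-\psi\|+C\cJ$, and hence $\|u\|^2\le C\|g-\psi\|^2+C\cJ$. For large $j$, substituting~\eqref{eq:gpsi} gives
\begin{equation}\label{eq:step2}
\|u\|^2\le C(B+\cJ).
\end{equation}

Choose $\varepsilon$ small enough that~\eqref{eq:step1} and~\eqref{eq:step2} imply
\[
\Ent_{\pi_\ell^U}f_\ell\ge\ell\Ent_p\varphi+B/2-C\cJ .
\]
By~\eqref{eq:step2} and the last inequality in~\eqref{eq:trunc}, $B\ge c\Ent_p\varphi-C\cJ$. This proves the lemma.
\end{proof}

\section{Mixing times of simplicial switch chains}\label{sec:mixing}

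We now derive the main theorem, and then return to the links. Fix $L$ as in Theorem~\ref{thm:mlsi}, and write $\bP=\bP_L$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A perfect matching exists by Lemma~\ref{lem:absorb}(ii).

\emph{Spectral gap.} Apply Theorem~\ref{thm:mlsi} to $f=1+\theta g$ and let $\theta\to0$. This gives
\begin{equation}\label{eq:poincare}
\Var_\pi g\le2C_L\,m\,\cE_{\bP}(g,g),
\end{equation}
which is the lower bound on the gap. For the upper bound, let $g$ be the indicator that a fixed edge is present. By Lemma~\ref{lem:marginals}, its mean $q$ satisfies $0<q\le Cm^{1-k}\le1/2$. The edge can disappear only when it is selected, so $\cE_{\bP}(g,g)\le qL/m$, while $\Var_\pi g\ge q/2$.

\emph{Upper bound on the mixing time.} Along the semigroup $e^{t(\bP-\bI)}$, the entropy of a density $f$ has derivative $-\cE_{\bP}(f,\log f)$. Hence Theorem~\ref{thm:mlsi} gives, for every starting matching $M_0$,
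\[
D\bigl(e^{t(\bP-\bI)}(M_0,\cdot)\,\Vert\,\pi\bigr)
\le e^{-t/(C_Lm)}\log\frac1{\pi_{\min}}\le Ce^{-t/(C_Lm)}\,m\log m .
\]
By Pinsker's inequality, the continuous-time chain is within $1/8$ of $\pi$ once $t\ge C_L'm\log m$.

We pass to discrete time as in~\cite[Thm.~20.3]{LP}. A step of $\bP$ restores the deleted edges with probability at least some $c_L\in(0,1)$. Put $b=1-c_L$, so that $\bP=(1-b)\bI+b\bP'$ for a Markov kernel $\bP'$ with stationary measure $\pi$. Thus $\bP^T$ makes a $\mathrm{Binomial}(T,b)$ number of steps of $\bP'$. The semigroup at time $(1-b)T$ makes a $\mathrm{Poisson}(b(1-b)T)$ number of such steps. After the Poisson variable is shifted up by $\lfloor b^2T\rfloor$, the two variables have equal variances, and their means differ by at most one. By the local central limit theorem, their total variation distance tends to zero as $T\to\infty$. Extra steps do not increase the distance to $\pi$, so
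\[
\|\bP^T(M_0,\cdot)-\pi\|_{\mathrm{TV}}\le\|e^{(1-b)T(\bP-\bI)}(M_0,\cdot)-\pi\|_{\mathrm{TV}}+o(1).
\]
Hence $t_{\mathrm{mix}}(\bP)=O_L(m\log m)$.

\emph{Lower bound on the mixing time.} Run the chain from $M_0$ for $T=\lfloor m\log m/(4L)\rfloor$ steps. Each edge of $M_0$ is never selected with probability $(1-L/m)^T\ge m^{-1/3}$, and these events are pairwise negatively correlated. By Chebyshev's inequality, at least $\sqrt m$ initial edges remain with probability $1-o(1)$. Under $\pi$, the expected number of edges shared with $M_0$ is $O(m^{2-k})=O(1)$, by Lemma~\ref{lem:marginals}. The distance to $\pi$ at time $T$ is therefore $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
We may assume that $j$ is large. By Lemma~\ref{lem:inherit}, it suffices to treat a set $U$ that is $(s,\gamma/2)$-robust. Fix a constant $L$ for which~\eqref{eq:poincare} holds with the parameter $\gamma/2$. Let $\phi$ be a function on the edges of $H[U]$ with mean zero and second moment one under $\pi_1^U$, and put $g(M)=\sum_{e\in M}\phi(e)$. Then
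\[
\Var_{\pi^U}g=j+j(j-1)\,\E_{\pi_1^U}(\phi\,\bW^U\phi).
\]
For the switch chain on $H[U]$, the energy of $g$ is the expected conditional variance of $\sum_{i\le L}\phi(X_i)$ given the other edges. This is at most $L^2$. Applying~\eqref{eq:poincare} to $H[U]$ gives $\E_{\pi_1^U}(\phi\,\bW^U\phi)\le C/j$.
\end{proof}

\section{Sampling and counting above Dirac thresholds}\label{sec:applications}

This section turns the mixing bound into algorithms and verifies robustness in the applications. In the corollaries, instances of bounded size are solved by enumeration.

\begin{proof}[Proof of Theorem~\ref{thm:algorithms}]
To find a starting state, take any partition of $V$ into blocks. While it contains a non-edge $A$, choose $s-1$ other blocks at random, and rematch them together with $A$ if they absorb it. By Lemma~\ref{lem:absorb}(i), each trial succeeds with probability at least $\gamma$. Each success reduces the number of non-edges. So $O(m+\log(1/\varepsilon))$ trials produce a perfect matching with probability at least $1-\varepsilon/2$. Then run $\bP_L$ for $\lceil\log_2(2/\varepsilon)\rceil$ times the mixing bound of Theorem~\ref{thm:main}. Each step takes constant time, which proves the sampling claim.

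For counting, we use the fact that robustness is preserved when edges are added. Extend $w$ by zero to all blocks. Divide the blocks, by lexicographic ranges, into $T=O(m)$ groups of size at most $c_1m^{k-1}$, where $c_1$ is a small constant. Let $w_i$ be obtained from $w$ by raising all weights in the first $i$ groups to $1$, and let $Z^{(i)}$ be the corresponding total weight of perfect matchings. Every $w_i$ satisfies our hypotheses with the same parameters. We have $Z^{(0)}=Z$, and $Z^{(T)}=\frac1{m!}\prod_i(k_im)!/(k_i!)^m$ is the number of partitions into blocks.

The ratio $Z^{(i-1)}/Z^{(i)}$ is the mean of a $[0,1]$-valued random variable. Namely, sample $M$ with the weights $w_i$, and multiply $w(e)$ over those $e\in M$ that lie in group $i$. By Lemma~\ref{lem:marginals}, $M$ meets this group with probability at most $Cc_1\le1/2$. So the mean is at least $1/2$, and the relative variance is at most $1$. Estimate each ratio by an average of $N=O(T/\varepsilon^2)$ independent samples. The product of the averages is unbiased and has relative variance at most $(1+1/N)^T-1\le\varepsilon^2/100$. Chebyshev's inequality gives the required accuracy. It suffices to generate each sample within total variation distance $1/(20NT)$, which gives the stated running time.
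\end{proof}

The next lemma is the standard fact that random subsets inherit minimum degree conditions; compare~\cite{FK}.

\begin{lemma}\label{lem:dirac}
Fix $F$, $d$, and $\eta>0$, where $F$ has $k$ vertices. There is a multiple $s$ of $k$ with the following property. If $G$ has at least $s$ vertices and $\delta_d(G)\ge\delta(F,d)+\eta$, then a uniformly random $s$-set through any given vertex induces a hypergraph with an $F$-factor with probability at least $1-1/(2k)$.
\end{lemma}

\begin{proof}
List the random set $S$ with the given vertex first and the others in random order. Fix $d$ positions in the list, and condition on the set $D$ of vertices occupying them. The degree of $D$ in $G[S]$, divided by $\binom{s-d}{r-d}$, has mean at least $\delta(F,d)+\eta-O(1/s)$. It changes by $O(1/s)$ when one vertex is exchanged. Here the constants depend only on $F$. By~\eqref{eq:azuma} and a union bound over positions, $\delta_d(G[S])\ge\delta(F,d)+\eta/2$ with probability at least $1-s^de^{-\Omega(\eta^2s)}$. Take $s$ large enough that this probability exceeds $1-1/(2k)$ and this degree condition forces an $F$-factor.
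\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dirac}]
Take $\kappa=1$. Let the edges of $H$ be the $k$-sets that span a copy of $F$ in $G$, and let $w(e)$ be the number of copies on $e$ divided by $k!$. Then $\beta=1/k!$ is admissible, and $G$ has exactly $(k!)^mZ$ $F$-factors. A uniform $F$-factor is obtained by sampling from $\pi$ and choosing a uniform copy of $F$ on each edge. By Lemma~\ref{lem:dirac}, $V$ is $(s,1/(2k))$-robust, so Theorems~\ref{thm:main} and~\ref{thm:algorithms} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The Hajnal--Szemer\'edi theorem~\cite{HS} gives $\delta(K_k,1)=1-1/k$. H\`an, Person, and Schacht~\cite{HPS} proved that $\delta(F,1)=5/9$ when $F$ is a single $3$-uniform edge. The positive statements therefore follow from Corollary~\ref{cor:dirac}.

For the negative statements, an FPRAS would distinguish a zero count from a positive one. So it is enough to show that existence is NP-hard. This is known~\cite{KO,Szy}, and we recall the reductions. Without degree conditions, both existence problems are NP-hard; see~\cite{KH} for $K_k$-factors.

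Given a graph $G_0$, add a set $A$ of $t$ vertices and a set $B$ of $(k-1)t$ vertices. Join each vertex of $B$ to all other vertices, and add no other edges. In a $K_k$-factor, the cliques covering $A$ use all of $B$. So the new graph has a $K_k$-factor exactly when $G_0$ does.

Given a $3$-uniform hypergraph $G_0$, add sets $A$ and $B$ of sizes $t$ and $2t$, and add every triple that meets $A$. In a perfect matching, the edges covering $B$ use all of $A$ and no vertex of $G_0$. So the new hypergraph has a perfect matching exactly when $G_0$ does.

If $t$ is a large constant multiple of $|V(G_0)|$, the normalized minimum degrees are arbitrarily close to $1-1/k$ and $1-(2/3)^2=5/9$, respectively.
\end{proof}

Finally, we return to prescribed degrees. Requiring a realization to lie inside a given host is an additional constraint of the kind proposed for study in~\cite{Rob}.

\begin{corollary}\label{cor:regular}
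Fix $k\ge3$, $1\le d<k$, $\Delta\ge1$, and $\eta>0$, and let $F$ be a single $k$-uniform edge. Let $G$ be a $k$-uniform hypergraph on $n$ vertices with $k\mid\Delta n$ and $\delta_d(G)\ge\delta(F,d)+\eta$. Then the simple spanning $\Delta$-regular subhypergraphs of $G$ can be sampled almost uniformly in polynomial time, and their number admits an FPRAS.
\end{corollary}

\begin{proof}
Replace each vertex of $G$ by $\Delta$ stubs. Let $H$ consist of the $k$-sets of stubs that project bijectively onto an edge of $G$. With probability $1-O(1/n)$, a random $s$-set through a given stub projects injectively, and its image is then a uniform $s$-set through the corresponding vertex. By Lemma~\ref{lem:dirac}, the set of stubs is $(s,1/(4k))$-robust for large $n$.

Each simple spanning $\Delta$-regular subhypergraph is the projection of exactly $(\Delta!)^n$ perfect matchings of $H$. There are $O_\Delta(n^k)$ pairs of edges of $H$ with the same projection. By Lemma~\ref{lem:marginals}, a uniform perfect matching contains such a pair with probability $O_\Delta(n^{k-2(k-1)})=o(1)$. Rejecting these matchings gives the sampler. Multiplying an estimate of $Z/(\Delta!)^n$ by an estimate of the acceptance probability gives the FPRAS.
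\end{proof}

\end{document}
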